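\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{{\rm GL}}\newcommand{\SO}{{\rm SO}}\newcommand{\rO}{{\rm O}}
\newcommand{\Ind}{{\rm Ind}}\newcommand{\sgn}{{\rm sgn}}\newcommand{\Aut}{{\rm Aut}}
\newcommand{\g}{\mathfrak g}\newcommand{\cC}{\mathcal C}\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\sn}{\mathsf n}\newcommand{\sm}{\mathsf m}\newcommand{\dd}{\mathrm d}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\title[Critical values for $\GL_1\times\rO(2n)$]{Eisenstein cohomology of hyperbolic manifolds and the critical values of $L$-functions for $\GL_1\times\rO(2n)$}
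\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\sigma$ be a cohomological cuspidal representation, with cuspidal Arthur parameter, of an arbitrary even orthogonal group over a totally real field. We prove the algebraicity of normalised ratios of critical values of $L(s,\chi\times\sigma)$ as the point and the character $\chi$ vary. We also prove the reciprocity law, with an undetermined sign in one explicit exceptional family. The main new case is that of groups without discrete series, where the transfer of $\sigma$ to $\GL_{2n}$ is not regular.
\end{abstract}
\maketitle

Let $f$ be a cuspidal eigenform of cohomological weight on $\GL_2$ over an imaginary quadratic field. Ghate \cite{Gh} showed that the critical values of its Asai $L$-function to the right of the centre are algebraic multiples of one period and a power of $2\pi i$. These critical integers all have the same parity, and passing from $m$ to $m+2$ multiplies the transcendental factor by $(2\pi i)^6$. For the Rankin--Selberg $L$-functions of Shimura \cite{Shim}, the critical integers are consecutive and the factor is $(2\pi i)^4$. Both are standard $L$-functions of orthogonal groups in four variables, of signatures $(3,1)$ and $(2,2)$.

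Bhagwat and Raghuram \cite{BR} generalised the second picture. They took the split group $\rO(2n)$ over a totally real field, with $n$ even, and a representation $\sigma$ in the discrete series at infinity. They proved that ratios of successive critical values of $L(s,\chi\times\sigma)$ are algebraic and Galois equivariant, assuming temperedness for the two middle points. Chen \cite{Ch1}, over $\Q$ and under regularity conditions, and then Castellano, Chen, Darshan and Raghuram \cite{CCDR} (see also \cite{JLS}), recovered and extended this by applying \cite{HR} to the transfer of $\sigma$ to $\GL_{2n}$. These results need the transfer to be regular, and they keep $\chi$ fixed. Here we allow every even orthogonal group and let $\chi$ vary. In particular we generalise the first picture to every rank.

\medskip
Let $F$ be totally real of degree $d$, and let $U$ be any nondegenerate quadratic space over $F$ of dimension $2n\geq4$, with discriminant character $\omega$. Let $\sigma$ be a cuspidal automorphic representation of $\rO(U)$ whose Arthur parameter $\Pi$ is cuspidal on $\GL_{2n}$. Assume that, at each real place $v$, it has the infinitesimal character of the algebraic representation of highest weight $\mu^v_1\geq\dots\geq\mu^v_n\geq0$. We say that $\sigma$ is of
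\begin{itemize}
\item \emph{discrete type} if, at every real $v$, both entries of the signature of $U$ are even and $\mu_n^v\geq1$; we then put $p=n$;
\item \emph{hyperbolic type} if, at every real $v$, both entries are odd; we then put $p=n-1$.
\end{itemize}
Put $a_{\min}=\min_v(\mu^v_p+n-p)$. We call $\sigma$ \emph{exceptional} if all four of the following conditions hold.
\begin{enumerate}
\item[(a)] $d$ is odd.
\item[(b)] $p\equiv2\pmod 4$.
\item[(c)] At every finite place, each irreducible orthogonal constituent of the Langlands parameter of $\Pi_v$ has even multiplicity. (This forces $\omega=1$.)
\item[(d)] $\mu^v_{2i-1}=\mu^v_{2i}$ for all real $v$ and all $i\leq p/2$.
\end{enumerate}
The letter $\chi$ denotes a Hecke character of finite order, and $\g(\chi)$ its Gauss sum. We have $L(s,\chi\times\sigma)=L(s,\chi\times\Pi)$, and we write $L_f$ for the finite part. A pair $(m,\chi)$ with $m\in\Z$ is \emph{critical} if the archimedean factors on both sides of the functional equation are finite at $m$. Put
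\[
\cL(m,\chi\times\Pi)=\frac{L_f(m,\chi\times\Pi)}{\bigl((2\pi i)^{dm}\g(\chi)\bigr)^{e}},\qquad
e=\begin{cases}n&\text{discrete type,}\\ n+1&\text{hyperbolic type, }m\geq1,\\ n-1&\text{hyperbolic type, }m\leq0.\end{cases}
\]

\begin{theorem}\label{main}
\begin{enumerate}
\item[(i)] If $\sigma$ is of neither type, there is no critical pair. In discrete type, $(m,\chi)$ is critical if and only if $1-a_{\min}\leq m\leq a_{\min}$. In hyperbolic type there are characters $\epsilon_v\in\{1,\sgn\}$ such that $(m,\chi)$ is critical if and only if these inequalities hold and, for all real $v$,
\[
\chi_v=\epsilon_v\,\sgn^m\ \text{ if }m\geq1,\qquad \chi_v=\epsilon_v\,\sgn^{m+1}\ \text{ if }m\leq0.
\]
The conjugates ${}^\eta\Pi$, for $\eta\in\Aut(\C)$, are automorphic, are finite in number, and have the same critical pairs. No critical value is zero.

\item[(ii)] Let $(m,\chi)$ and $(m',\chi')$ be critical. In discrete type assume that $\chi_\infty=\chi'_\infty$. Define $j\in\{0,1\}$ by $\chi_v\,\sgn^m=\chi'_v\,\sgn^{m'+j}$ for all real $v$. Then
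\[
R(\Pi,\chi,\chi')=\g(\omega)^j\,\frac{\cL(m,\chi\times\Pi)}{\cL(m',\chi'\times\Pi)}
\]
is algebraic, and for every $\eta\in\Aut(\C)$,
\[
\eta\bigl(R(\Pi,\chi,\chi')\bigr)=\pm R({}^\eta\Pi,{}^\eta\chi,{}^\eta\chi').
\]

\item[(iii)] The sign is $+$ if $\sigma$ is not exceptional, and also if $\sigma$ is of discrete type and $\chi=\chi'$. In these cases $R(\Pi,\chi,\chi')$ lies in the field of rationality $\Q(\Pi,\chi,\chi')$.
\end{enumerate}
\end{theorem}

These are the relations predicted by Deligne \cite{De} and Blasius \cite{Bl}. The rationality theorem of \cite{BR} is the case of discrete type with $U$ split, $\chi'=\chi$ and $m'=m+1$. Our main contribution is the hyperbolic type, where the theorem says that one period governs all critical values of all twists. There $0$ occurs twice in the infinitesimal character of $\Pi_v$, so no twist of $\Pi$ is cohomological on $\GL_{2n}$. Moreover $0,1$ is the only possible pair of successive critical integers, so a theorem on successive ratios cannot compare the other values. We do not settle the sign for exceptional $\sigma$; see Sect.\,\ref{final}.

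\medskip
For the proof we enlarge $\Pi$ by at most three summands whose $L$-values are known, and realise the sum on a group $G$ of signature $(2N-1,1)$ at every real place. Cusp forms on $G$ have cohomology in degree $d(N-1)$. A group of signature $(2N,1)$ containing $G$ has rank-one Eisenstein classes in the complementary degree $dN$. The cup product is the integral of Murase--Sugano \cite{MS} and Ginzburg--Piatetski-Shapiro--Rallis \cite{GPSR}. It represents our $L$-function divided by $L$-functions whose critical values are understood. The archimedean factor turns out to be the integral of a positive polynomial over a rational polytope, which gives its nonvanishing and its rationality together. For trivial coefficients, a nonvanishing result of this kind is due to Kobayashi and Speh \cite{KS}. Auxiliary isobaric sums are used for a similar purpose on general linear groups by Mahnkopf \cite{Ma} and Chen \cite{Ch2}.

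Like \cite{BR}, we use Arthur's classification \cite{Ar}, and we inherit its dependence on the twisted weighted fundamental lemma.

\section{Preliminaries on Arthur parameters and cohomology}

\subsection{Notation}
We write $\A$ for the ad\`eles of $F$ and identify real places with embeddings $F\to\C$. For $\eta\in\Aut(\C)$, let $u_\eta\in\widehat\Z^\times\subset\A_f^\times$ be the value of the cyclotomic character. Gauss sums are normalised as in \cite{CCDR}, so that $\eta(\g(\chi))={}^\eta\chi(u_\eta)\g({}^\eta\chi)$. Parabolic induction is normalised. The representation of $W_\R$ induced from $(z/\bar z)^{\ell/2}$ is denoted $I(\ell)$.

A unitary generic representation of $\GL_N(\R)$ with infinitesimal character in $\Z^N$ or $(\frac12+\Z)^N$ is tempered. Indeed its exponents lie both in $\frac12\Z$ and in $(-\frac12,\frac12)$.

\subsection{Arthur parameters}
The \emph{Hecke system} of an automorphic representation, or of a Hecke eigenclass, is its family of Satake parameters at almost all places, taken in the standard representation. An isobaric representation is determined by its Hecke system \cite{JS}.

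A \emph{generic parameter} of rank $n$ is an isobaric sum $\Pi=\boxplus\Pi_i$ on $\GL_{2n}$ of distinct self-dual cuspidal representations of orthogonal type. We denote its local parameters by $\phi_v$. It has \emph{weight} $\mu$ if for real $v$ the infinitesimal character of $\Pi_v$ is $\{\pm a_j^v\}$, where $a_j^v=\mu_j^v+n-j$. In that case
\begin{equation}\label{phiv}
\phi_v=\bigoplus_{a_j^v>0}I(2a_j^v)\oplus\phi_v^0,
\end{equation}
where $\phi_v^0=0$ if $\mu_n^v>0$, and otherwise $\phi_v^0$ is a sum of two characters from $\{1,\sgn\}$. We use the following results.

\smallskip\noindent
\textbf{(A1)} (\cite[Thm.\,1.1.2, Sect.\,2.5]{Shin}.) Let $U$ be a quadratic space and $\pi$ a discrete automorphic representation of $\SO(U)$. There is a self-dual $\Psi(\pi)=\boxplus\pi_i[N_i]$, where $\pi_i$ is unitary cuspidal and
\[
\pi_i[N]=\pi_i|\cdot|^{(N-1)/2}\boxplus\dots\boxplus\pi_i|\cdot|^{(1-N)/2},
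\]
with the following properties. It has the infinitesimal characters of $\pi$. Outside a finite set depending only on $U$, it has the Satake parameter of $\pi$ at every place where $\pi$ is unramified. If $\dim U$ is even and all $N_i=1$, then $\Psi(\pi)$ is a generic parameter \cite[Thm.\,2.1]{CZ2}.

Note that all $N_i=1$ as soon as one of these Satake parameters has no two entries with ratio $q_v$, the order of the residue field.

\smallskip\noindent
\textbf{(A2)} (\cite{Ar,AG}, \cite[Sect.\,2]{CZ2}.) Let $\Pi=\boxplus\Pi_i$ be a generic parameter. Let $A_v$ be the $\mathbb F_2$-vector space whose basis is the set of irreducible orthogonal constituents of $\phi_v$. Let $z_v(\Pi_i)\in A_v$ be the sum, with multiplicities, of those in the parameter of $\Pi_{i,v}$. Fix a global Whittaker datum. The characters $\lambda_v$ of $A_v$ then parametrise the pairs $(U_v,\pi_v)$, where $U_v$ is a quadratic space of dimension $2n$ with discriminant character $\det\phi_v$ and $\pi_v$ lies in the $L$-packet of $\phi_v$ for $\rO(U_v)$. Suppose that almost all $\lambda_v$ are trivial and
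\begin{equation}\label{amf}
\prod_v\lambda_v(z_v(\Pi_i))=1\quad\text{for every }i.
\end{equation}
Then the $U_v$ come from a global space $U$, and $\otimes\pi_v$ is discrete automorphic. Every discrete representation with the Hecke system of $\Pi$ arises in this way. Restriction of automorphic forms gives those of $\SO(U)$.

\smallskip\noindent
\textbf{(A3)} Suppose that $v$ is real and $\phi_v^0=\epsilon_v\oplus\epsilon_v$. Then $U_v$ has signature $(2n-1,1)$ or $(1,2n-1)$ if and only if the values of $\lambda_v$ on $I(2a_1^v),\dots,I(2a^v_{n-1})$ alternate. Indeed $\pi_v$ is induced from a discrete series in $2n-2$ variables with the same values, and a change of sign corresponds to a compact simple root \cite[Sect.\,12]{GP}.

\subsection{Cohomology}\label{coh}
Let $G=\SO(U)$ with $\dim U\geq4$, and let $M$ be an irreducible algebraic representation of $G(F\otimes\C)$. We consider the cohomology with coefficients in $M$ of
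\[
\cS^G=G(F)\backslash G(\A)/K_\infty^\circ K_f,
\]
in the limit over neat $K_f$. An automorphism $\eta$ maps it semilinearly to the cohomology with coefficients in ${}^\eta M$. This map commutes with $G(\A_f)$ and with $\pi_0(K_\infty)$. Let $H_!$ be the image of $H_c$ in $H$; it is also the kernel of restriction to the Borel--Serre boundary.

We recall four facts from \cite{Bo}, \cite[Sect.\,3.2]{HR} and \cite{Wa}.
\begin{itemize}
\item Every class in $H_!$ is represented by a harmonic form with coefficients in the discrete spectrum.
\item Cuspidal cohomology injects into $H_!$.
\item A closed cuspidal form defines a class in $H_c$. Its cup product with a closed automorphic form of complementary degree is computed by integration.
\item A discrete automorphic representation that is tempered at infinity is cuspidal.
\end{itemize}

\begin{lemma}\label{bdry}
The Hecke system of a generic parameter does not occur in the cohomology of the boundary of $\cS^G$.
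\end{lemma}
\begin{proof}
A system in the boundary is induced from one in the cohomology of a proper Levi subgroup, and the latter is automorphic \cite{Fr}. By (A1) it is the system of an isobaric sum containing $\pi\boxplus\pi^\vee$ for some cuspidal $\pi$. The summands of a generic parameter, however, are self-dual and distinct.
\end{proof}

\section{Galois conjugates and the critical set}

\subsection{Galois conjugation}
Clozel's theorem \cite{Cl} does not apply when some $\mu_n^v=0$, so we need a substitute.

\begin{proposition}\label{conj}
Let $\Pi$ be a generic parameter of rank $n\geq2$ and weight $\mu$. For each $\eta\in\Aut(\C)$ there is a generic parameter ${}^\eta\Pi$ of weight ${}^\eta\mu=(\mu^{\eta^{-1}v})_v$ whose Weil--Deligne parameter at every finite $v$ is ${}^\eta\phi_v$. There are only finitely many ${}^\eta\Pi$.
\end{proposition}
\begin{proof}
Taking all $\lambda_v=1$ in (A2) gives a discrete representation $\pi$ of a group $G=\SO(U)$ with parameter $\Pi$. At infinity it is tempered, with the infinitesimal character of an algebraic representation. So it is cuspidal and cohomological \cite{SR}. Then ${}^\eta\pi_f$ occurs in $H_!$ for the conjugate coefficients, and hence is the finite part of a discrete representation $\pi'$. Cohomology at a fixed level is finite-dimensional, so there are finitely many ${}^\eta\pi_f$.

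The half-sum of positive roots of $G$ is integral, so the Satake parameters of $\pi'$ are the $\eta$-conjugates of those of $\pi$. The latter have absolute values strictly between $q_v^{-1/2}$ and $q_v^{1/2}$ \cite{JS}. Thus no two have ratio $q_v$, and $\eta$ preserves this property. By (A1), ${}^\eta\Pi:=\Psi(\pi')$ is a generic parameter of weight ${}^\eta\mu$. By (A2), its local parameter $\phi'_v$ is that of ${}^\eta\pi_v$.

To identify $\phi_v'$ we use Plancherel measures, following the idea of \cite[App.\,A]{GI}. Let $\rho$ be an irreducible $r$-dimensional representation of the Weil group of $F_v$, and $\pi(\rho)$ the corresponding supercuspidal representation. By \cite[Thm.\,4.4]{CZ1}, the Plancherel measure of $\pi(\rho)|\cdot|^s\otimes\pi_v$ is $\gamma(s,\rho\otimes\phi_v)\gamma(-s,\rho^\vee\otimes\phi_v)$ times exterior square factors of $\rho$. Put $Y=q_v^{-s}$. Up to a monomial, the product of the first two factors is
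\[
\prod_{\alpha\in D(\rho,\phi_v)}\frac{(1-\alpha Y)^2}{(1-q_v\alpha Y)(1-q_v^{-1}\alpha Y)},
\]
where $D(\rho,\phi_v)$ is the multiset of Frobenius eigenvalues on the inertia invariants of $\rho\otimes\phi_v$, ignoring monodromy. This rational function determines the multiset.

The Plancherel measure has a purely algebraic definition \cite[Ch.\,IV]{Wal}. The normalising character of the induction is $|\det|^{n+(r-1)/2}$, and $\rho\mapsto\pi(\rho)|\det|^{(r-1)/2}$ commutes with $\eta$ \cite{He}. Therefore $D({}^\eta\rho,\phi'_v)=\eta D(\rho,\phi_v)$ for every $\rho$, so $\phi'_v$ and ${}^\eta\phi_v$ agree on the Weil group. Both are parameters of generic representations of $\GL_{2n}(F_v)$, and such a representation is determined by its supercuspidal support.
\end{proof}

\subsection{Critical pairs}\label{crit}
Let $\sigma$ be as in Thm.\,\ref{main}. If $U_v$ has signature $(2n-q,q)$, then $\det\phi_v=\sgn^{n+q}$. Also $\det I(2a)=\sgn$. Hence $q$ is odd exactly when $\phi_v^0=\epsilon_v\oplus\epsilon_v$ for some $\epsilon_v$, and $q$ is even exactly when $\phi_v^0$ is $0$ or $1\oplus\sgn$. In particular the type depends only on $\Pi$.

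If some $\phi_v^0=1\oplus\sgn$, the archimedean factor contains $\Gamma(s)$ and nothing is critical. Suppose that $q$ is odd at one place $v$. Every ${}^\eta\Pi$ has central character $\omega$, so $\mu_n^{\eta^{-1}v}=0$ for all $\eta$. Thus $\mu_n$ vanishes at all real places, and a place of even signature would have $\phi^0=1\oplus\sgn$. This leaves the two types.

In these types $L(s,\chi_v\times\Pi_v)$ is $\prod_{j\leq p}\Gamma_\C(s+a_j^v)$, multiplied in hyperbolic type by $\Gamma_\R(s+\delta)^2$, where $\chi_v\epsilon_v=\sgn^\delta$ and $\delta\in\{0,1\}$. The list in Thm.\,\ref{main}(i) follows. The critical values are nonzero for $m\geq1$ by \cite{JS0}, and for $m\leq0$ by the functional equation. To finish (i) it remains to show that ${}^\eta\Pi$ has the same $\epsilon_v$ as $\Pi$. This is part of Prop.\,\ref{right}.

\subsection{Exponents}
Let $A(m,\chi)\neq0$ be an expression in $L$-values of some automorphic representations. Let ${}^\eta\!A(m,\chi)$ be the same expression with $\chi$ and these representations replaced by their $\eta$-conjugates. Given $e\in\Z$, put
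\begin{equation}\label{defc}
c_\eta(m,\chi)=\eta\left(\frac{A(m,\chi)}{((2\pi i)^{dm}\g(\chi))^e}\right)\frac{((2\pi i)^{dm}\g({}^\eta\chi))^e}{{}^\eta\!A(m,\chi)}.
\end{equation}
We say that $A$ has \emph{exponent} $e$ on a set of pairs if each $c_\eta$ is constant on that set. Exponents add under products. For a family $\epsilon=(\epsilon_v)$ of characters in $\{1,\sgn\}$, let
\[
\cC(a,\epsilon)=\{(m,\chi):1\leq m\leq a,\ \chi_v=\epsilon_v\,\sgn^m\text{ for all real }v\}.
\]
The following exponents on $\cC(a,\epsilon)$ are known.

\smallskip\noindent
\textbf{(L1)} (Siegel--Klingen; see \cite[Sect.\,3]{Shim}.) If $\omega_1$ is a quadratic character with archimedean components $\epsilon_v$, then $L_f(m,\chi\omega_1)$ has exponent $1$. Also $L_f(2m,\chi^2)$ has exponent $2$.

\smallskip\noindent
\textbf{(L2)} Let $\Sigma$ be regular algebraic and cuspidal on $\GL_{2r}$, and of symplectic type up to twist; the last condition is automatic for $r=1$. Suppose the points $m+\frac12$ are critical and to the right of the centre. Then $L_f(m+\frac12,\chi\times\Sigma)$ has exponent $r$. For $r=1$ this is due to Shimura \cite[Thm.\,4.3]{Shim}. In general it is the reciprocity law \cite[Thm.\,7.1.2]{GR} together with the archimedean period relations of \cite{JST}; see also \cite{JLST}.

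\section{Differential forms on hyperbolic space}\label{arch}

This section concerns one real place, which we drop from the notation.

\subsection{Coordinates}
Let $n=p+1\geq2$, and let $W$ be a positive definite real space of dimension $2p+1$. Form the orthogonal sums
\[
V=W\oplus\R y_0,\quad \tilde V=V\oplus\R y_1,\qquad (y_0,y_0)=-1,\quad (y_1,y_1)=1.
\]
Let $H\subset G\subset\tilde G$ be the special orthogonal groups of $W\subset V\subset\tilde V$. Put $u_\pm=y_0\pm y_1$. The stabiliser $P$ of $\R u_+$ is generated by $H$ and the elements $\sm(b)$, $b\in\R^\times$, and $\sn(x)$, $x\in W$. Here $\sm(b)$ fixes $W$ and multiplies $u_\pm$ by $b^{\pm1}$, while $\sn(x)$ fixes $u_+$ and
\[
\sn(x)w=w+(w,x)u_+\quad(w\in W),\qquad \sn(x)u_-=u_-+2x+|x|^2u_+.
\]
Let $\tilde X=\{y\in\tilde V:(y,y)=-1\}$ and $X=\tilde X\cap V$. These are the quotients of $\tilde G$ and $G$ by the identity components of maximal compact subgroups. Their two sheets are exchanged by the involution $y\mapsto-y$.

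The map $(x,b)\mapsto\sn(x)\sm(b)y_0$ identifies $W\times\R^\times$ with $\tilde X$. The subspace $X$ is given by $b^2+|x|^2=1$, and its points are $b^{-1}(y_0+x)$. So each sheet of $X$ is the unit ball in $W$, and an orientation of $W$ gives a $G$-invariant orientation of $X$.

Choose a unit vector $w_0\in W$ with orthogonal complement $W_0$. Choose $w_1,\dots,w_p\in W_{0,\C}$ with $(w_i,w_j)=0$ and $(w_i,\bar w_j)=\delta_{ij}$. Put $x_0=(w_0,x)$ and $z_j=(w_j,x)$, so that $|x|^2=x_0^2+2\sum|z_j|^2$. We abbreviate $w_{[j]}=w_1\wedge\dots\wedge w_j$ and $\dd z=\dd z_1\wedge\dots\wedge\dd z_p$.

We regard relative Lie algebra cochains as equivariant vector-valued forms on $X$ or $\tilde X$. For an induced representation, evaluation at $1$ identifies these with forms that are equivariant under the parabolic subgroup.

\subsection{Coefficient systems}\label{coef}
Fix $\mu=(\mu_1,\dots,\mu_p,0)$ and an integer $k$ with $0\leq k\leq\mu_p$. Put $l_j=\mu_j-\mu_{j+1}$ for $j<p$, and $l_p=\mu_p-k$. Consider the tensors
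\[
\mathbf v=\bigotimes_{j=1}^p w_{[j]}^{\otimes l_j}\otimes w_{[p]}^{\otimes k},\qquad
\tilde{\mathbf v}_k=\bigotimes_{j=1}^p w_{[j]}^{\otimes l_j}\otimes(w_{[p]}\wedge u_-)^{\otimes k}.
\]
The first is independent of $k$. It generates an irreducible $G$-module $M$ of highest weight $\mu$, which contains $\bar{\mathbf v}$. The second generates an irreducible $\tilde G$-module $\tilde M_k$ of highest weight $(\mu_1,\dots,\mu_p,k)$.

Define a $G$-invariant pairing $\beta_k:\tilde M_k\times M\to\C$ factor by factor. On the last $k$ factors use $(A,B)\mapsto-(A,B\wedge y_1)$, and on the others the usual determinant pairing. Then $\beta_k(\tilde{\mathbf v}_k,\cdot)=(\mathbf v,\cdot)$.

The two vectors
\[
t_0=\dd z\wedge\dd x_0\otimes(\mathbf v,\cdot)\in\textstyle\bigwedge^nW_\C^*\otimes M^*,\qquad \dd z\wedge\dd x_0\otimes\tilde{\mathbf v}_k\in\bigwedge^nW_\C^*\otimes\tilde M_k
\]
are highest weight vectors for $H$, of weight $\nu=(\mu_1+1,\dots,\mu_p+1)$. Let $T$ be the irreducible module generated by $t_0$; it is independent of $k$. Let $\kappa_k:T\to\bigwedge^nW_\C^*\otimes\tilde M_k$ be the $H$-map sending $t_0$ to the second vector.

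These definitions make sense for any Witt basis of $W_\C$. Two Witt bases are conjugate under $H(\C)$ up to the sign of $w_0$, and that sign affects both vectors equally. Hence $M$, $\tilde M_k$, $\beta_k$, $T$ and $\kappa_k$ are independent of the basis. In particular they are compatible with semilinear isometries of $W_\C$.

\subsection{The Eisenstein cochain}
Fix $\epsilon\in\{1,\sgn\}$ and put
\[
\chi=\epsilon\,\sgn^{k+1},\qquad\varsigma=\epsilon\,\sgn^p,\qquad s_0=k+\tfrac12.
\]
For $t\in T$ define an $\tilde M_k$-valued $n$-form on $\tilde X$ by
\[
\Omega_{t,s}=\varsigma(b)\,|b|^{s-s_0}\,\sn(x)\kappa_k(t).
\]
Since $\sm(b)\tilde{\mathbf v}_k=b^{-k}\tilde{\mathbf v}_k$ and $\sm(b)\sn(x)\sm(b)^{-1}=\sn(bx)$, we have
\[
\sm(b)^*\Omega_{t,s}=\chi(b)|b|^{s+n-1/2}\,\sm(b)\Omega_{t,s}.
\]
So $t\mapsto\Omega_{t,s}$ defines a cochain $\Omega_s$ for $\cI(s)\otimes\tilde M_k$, where $\cI(s)=\Ind_P^{\tilde G}(\chi|\cdot|^s\otimes T^*)$. The standard intertwining operator $\cI(s)\to\cI(-s)$ is holomorphic and nonzero at $s_0$, because $s_0>0$.

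\begin{lemma}\label{int}
The cochain $\Omega_s$ is closed exactly when $s=s_0$. The intertwining operator maps $\Omega_{s_0}$ to a coboundary, and to $0$ if $k=0$.
\end{lemma}
\begin{proof}
Modulo the vectors $\sn(x)w_j=w_j+z_ju_+$ we have
\[
\sn(x)u_-\equiv u_-+2\textstyle\sum z_j\bar w_j+2x_0w_0+x_0^2u_+.
\]
Thus $\sn(x)\tilde{\mathbf v}_k$ is a polynomial in $z_1,\dots,z_p,x_0$ alone. This proves the first assertion for $t_0$, and hence for all $t$.

The involution $y\mapsto-y$ commutes with the intertwining operator and multiplies $\Omega_s$ by $\varsigma(-1)$. Let $\mathfrak n$ be the Lie algebra of $\sn(W)$. By \cite[III.3.3]{BW}, the cohomology of $\cI(\pm s_0)\otimes\tilde M_k$ comes from the part of $H^\bullet(\mathfrak n,\tilde M_k)$ on which $\sm(b)$ acts by $b^{-(n-1/2\pm s_0)}$. So the involution acts on it by $\chi(-1)(-1)^{n-1/2\pm s_0}$. For $-s_0$ this sign is $-\varsigma(-1)$, and the image of $\Omega_{s_0}$ is therefore a coboundary.

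Let $k=0$. A cochain of degree $n$ is determined by its value at $y_0$ on $t_0$, which has weight $\nu$. That weight space is spanned by $\dd z\wedge\dd x_0\otimes\tilde{\mathbf v}_0$ and $\dd z\wedge\dd b\otimes\tilde{\mathbf v}_0$. The involution has opposite signs on the two corresponding cochains. So the image of $\Omega_{s_0}$ is a multiple of $\Omega_{-s_0}$. It is closed, hence zero.
\end{proof}

\subsection{The tempered cochain}\label{temp}
Let $P'\subset G$ be the stabiliser of the line through $u'=y_0+w_0$. Define $\sm'(b')$ and $\sn'(x')$, for $x'\in W_0$, as above with $(W_0,w_0)$ in place of $(W,y_1)$. The $L$-packet of $G$ for $\bigoplus_{j\leq p}I(2a_j)\oplus\epsilon\oplus\epsilon$ consists of the one representation
\[
\pi_{\mu,\epsilon}=\Ind_{P'}^G(\epsilon\otimes\xi),
\]
where $\xi$ is the representation of $\SO(W_0)$ of highest weight $\nu$. By the branching law, $\pi_{\mu,\epsilon}$ contains $T$ once; fix an embedding $\iota$. The cohomology of $\pi_{\mu,\epsilon}\otimes M$ equals the space of cochains. It is a line in degrees $p$ and $p+1$, and zero otherwise \cite[II.3.1, III.5.1]{BW}.

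The point $b^{-1}(y_0+x)$ of $X$ equals $\sn'(x')\sm'(b')y_0$, where $b'=b/(1-x_0)$ and $x'$ has coordinates $z_j'=z_j/(1-x_0)$. The form
\[
\theta=\varsigma(b')\,\dd\bar z'_1\wedge\dots\wedge\dd\bar z'_p\otimes\sn'(x')\bar{\mathbf v}
\]
transforms under $\sm'(b)$ by $\epsilon(b)|b|^p$ and generates $\xi^*$ under $\SO(W_0)$. By Frobenius reciprocity it gives a generator $\Theta$ of the cochains of degree $p$. We have $\theta=\Lambda(\Theta)$ for a continuous linear form $\Lambda$ on the smooth vectors of $\pi_{\mu,\epsilon}$.

\subsection{The archimedean integral}

\begin{proposition}\label{archint}
For $\Re(s)\gg0$ we have $\int_X\beta_k(\Omega_{t,s}\wedge\Theta)=Z_k(s)\,\iota(t)$. The function $Z_k$ continues holomorphically to a half-plane containing $s_0$, and
\[
Z_k(s_0)=C\cdot J(\mu,k).
\]
Here $C\neq0$ is independent of $k$, and $J(\mu,k)$ is a positive rational number depending only on $\mu$ and $k$.
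\end{proposition}
\begin{proof}
On $X$, the function $|b|^{-1}$ is the hyperbolic cosine of the distance to $\pm y_0$. So the integral converges for $\Re(s)\gg0$. It is $H$-equivariant in $t$, hence a multiple of $\iota$. Applying $\Lambda$ gives
\[
Z_k(s)\,\Lambda(\iota t_0)=\int_X\beta_k(\Omega_{t_0,s}\wedge\theta).
\]
The two signs $\varsigma$ cancel, so the two sheets contribute equally.

Put $c=(1-x_0)^{-1}$, so that $\sn'(x')\bar w_j=\bar w_j+c\bar z_ju'$. Using $(u_\pm,u')=-1$, we find
\begin{align*}
(\sn(x)w_i,\sn'(x')\bar w_j)&=\delta_{ij}-cz_i\bar z_j,&(\sn(x)w_i,y_1)&=z_i,\\
(\sn(x)u_-,\sn'(x')\bar w_j)&=c\bar z_j(1-|x|^2),&(\sn(x)u_-,y_1)&=|x|^2-1.
\end{align*}
These are the entries of an $n\times n$ matrix. Put $r_j=c|z_j|^2$. For $j\leq p$, the leading minor of size $j$ is $1-r_1-\dots-r_j$. Adding $c\bar z_j$ times the last column to the $j$-th column, for each $j$, shows that the determinant is $|x|^2-1$. Hence
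\[
\beta_k(\sn(x)\tilde{\mathbf v}_k,\sn'(x')\bar{\mathbf v})=(1-|x|^2)^k\prod_{j=1}^p(1-r_1-\dots-r_j)^{l_j}.
\]
The product of the differentials is $c^p\,\dd z\wedge\dd x_0\wedge\dd\bar z$. After integration over the arguments of the $z_j$, it becomes $\dd r_1\cdots\dd r_p\,\dd x_0$ times a nonzero constant depending only on $p$. Moreover
\[
b^2=1-|x|^2=(1-x_0)(1+x_0-2\textstyle\sum r_j).
\]
So the ball becomes the polytope $\mathcal P$ defined by $r_j\geq0$ and $2\sum r_j\leq1+x_0\leq2$. The integral is therefore holomorphic for $\Re(s)>s_0-2$. Up to a nonzero constant independent of $k$, its value at $s_0$ is
\[
J(\mu,k)=\int_{\mathcal P}(1-x_0)^k\bigl(1+x_0-2{\textstyle\sum} r_j\bigr)^k\prod_{j=1}^p(1-r_1-\dots-r_j)^{l_j}\,\dd r\,\dd x_0.
\]
The integrand has integer coefficients and is positive in the interior of the rational polytope $\mathcal P$. So $J(\mu,k)\in\Q_{>0}$. This also shows that $\Lambda(\iota t_0)\neq0$.
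\end{proof}

\section{Cuspidal cohomology of hyperbolic manifolds}\label{cusp}

Call a generic parameter $\Pi$ of weight $\mu$ and rank $n=p+1\geq2$ \emph{Lorentzian} if it occurs in the discrete spectrum of some $\SO(V)$, where $V$ has signature $(2n-1,1)$ or $(1,2n-1)$ at each real place. We fix such a $\Pi$, not necessarily cuspidal, in Sects.\,\ref{cusp}--\ref{cup}. It has $\phi_v^0=\epsilon_v\oplus\epsilon_v$ for every real $v$, and we put $a_{\min}=\min_v\mu_p^v+1$.

After scaling the form we may write $V=W\oplus Fy_0$, with $W$ totally positive definite and $(y_0,y_0)=-1$. Then $H$, $G$, $\tilde G$ and $P$ are defined over $F$. From now on $X$, $\tilde X$, $M$, $\tilde M_k$, $T$, $\Theta$ and the other objects of Sect.\,\ref{arch} denote products over the real places. By Sect.\,\ref{coef}, the map $1\otimes\eta$ on $W\otimes_\Q\C$ carries $M$, $\tilde M_k$, $\beta_k$, $T$ and $\kappa_k$ to their counterparts of weight ${}^\eta\mu$.

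\subsection{Cuspidal classes}
Let $\cU(\Pi)$ be the space of $G(F_\infty)$-maps from $\pi_{\mu,\epsilon}$ to the cusp forms with Hecke system $\Pi$. It is a nonzero semisimple $G(\A_f)$-module. For $\Phi\in\cU(\Pi)$, the formula $\Theta_\Phi(y,g)=\Phi(\Theta(y))(g)$, with $y\in X$ and $g\in G(\A_f)$, defines a closed cuspidal form on $\cS^G$.

\begin{lemma}\label{cuspclass}
The parameter ${}^\eta\Pi$ occurs on the same group $G$ and has the same characters $\epsilon_v$. There is an $\eta$-linear $G(\A_f)$-equivariant bijection $\Phi\mapsto{}^\eta\Phi$ from $\cU(\Pi)$ to $\cU({}^\eta\Pi)$ such that $\eta[\Theta_\Phi]=[\Theta_{{}^\eta\Phi}]$ in $H_c^{dp}$.
\end{lemma}
\begin{proof}
By Lem.\,\ref{bdry}, the $\Pi$-parts of $H_c$ and $H_!$ coincide. By (A2), every discrete representation with Hecke system $\Pi$ has archimedean component $\pi_{\mu,\epsilon}$. Sects.\,\ref{coh} and \ref{temp} now show that $\Phi\mapsto[\Theta_\Phi]$ is an isomorphism onto the $\Pi$-part of $H_c^{dp}(\cS^G,M)$. Applying $\eta$, we see that ${}^\eta\Pi$ occurs in $H_!$ for $G$, so the same description holds for it. The involution at $v$ acts on the $\Pi$-part by $(-1)^p\epsilon_v(-1)$, and it commutes with $\eta$.
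\end{proof}

\subsection{An auxiliary representation}
Let $\mathcal A(T)$ be the space of smooth functions $\varphi:H(\A_f)\to T$ with $\varphi(\gamma h)=\gamma\varphi(h)$ for $\gamma\in H(F)$. Its irreducible submodules $\tau_f$ are the finite parts of the automorphic representations $\tau$ of the definite group $H$ with $\tau_\infty=T^*$. The map $\varphi\mapsto{}^\eta\varphi=\eta\circ\varphi$ defines ${}^\eta\tau$. Consider the $H(\A_f)$-invariant pairing
\[
B(\varphi,\Phi)=\int_{H(F)\backslash H(\A_f)}\Phi\bigl(\iota\varphi(h)\bigr)(h)\,\dd h.
\]
Fix an irreducible submodule $\pi_f\subset\cU(\Pi)$. The next argument is a variant of the restriction method of Burger--Sarnak \cite{BS} and Harris--Li \cite{HL}.

\begin{lemma}\label{aux}
There exist $\tau$, $\varphi\in\tau_f$ and $\Phi\in\pi_f$ such that $B(\varphi,\Phi)\neq0$ and $\Sigma=\Psi(\tau)$ is an isobaric sum of unitary regular algebraic cuspidal representations $\Sigma_i$ of symplectic type. Moreover $\Psi({}^\eta\tau)=\boxplus\,{}^\eta\Sigma_i$, and $L_f(m+\frac12,\chi\times\Sigma)$ has exponent $p$ on $\cC(a_{\min},\epsilon)$.
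\end{lemma}
\begin{proof}
Choose a finite place $v$ at which $V$ and $W$ are split, $\pi_v$ is unramified, and (A1) applies to $H$. Put $q=q_v$. Let $\Delta$ be the element of the spherical Hecke algebra of $H(F_v)$ with Satake transform $\prod_{i\neq j}(\alpha_i-q\alpha_j)$, where $\alpha_1,\dots,\alpha_{2p}$ is the standard Satake parameter.

The Satake parameters of $\pi_v$ are bounded by $q^{\vartheta}$ for some $\vartheta<\frac12$. Let $\lambda$ be a dominant cocharacter of $H$, and put $|\lambda|=\sum\lambda_i$. The half-sums of positive roots satisfy $\langle\rho_G,\lambda\rangle=\langle\rho_H,\lambda\rangle+\frac12|\lambda|$. So on the double coset of $\lambda$ the spherical function of $\pi_v$ is bounded by a polynomial in $|\lambda|$ times
\[
q^{-\langle\rho_H,\lambda\rangle-(1/2-\vartheta)|\lambda|}.
\]
Its restriction to $H(F_v)$ is thus square-integrable, and it is nonzero at $1$. The transform of $\Delta$ has no zero on unitary parameters. By the spherical Plancherel theorem, $\Delta$ does not kill the spherical vector of $\pi_v$.

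Take $\Phi\neq0$ spherical at $v$. The cusp form $(\Delta\Phi)(\iota t_0)$ is then nonzero. By weak approximation, $G(F)G(\A_f^v)$ is dense in $G(\A)$. After translating $\Phi$ by an element of $G(\A_f^v)$, we may therefore assume that this form is nonzero at $1$. Decomposing the restriction to $H$ gives $\tau$ and $\varphi$ with $B(\varphi,\Phi)\neq0$, where $\tau_v$ is unramified and not killed by $\Delta$. By (A1), $\Psi(\tau)$ is a sum of unitary cuspidal representations $\Sigma_i$.

At each real place the infinitesimal character of $\Sigma$ is $\{\pm(a_j+\frac12):j\leq p\}$. Its parameter is tempered, so it is $\bigoplus_j I(2a_j+1)$, which is multiplicity-free. Thus each $\Sigma_i$ is regular algebraic. Since $\Sigma_i^\vee$ is a summand of $\Sigma$ with the same archimedean parameter, it equals $\Sigma_i$. That parameter is not orthogonal, so $\Sigma_i$ is symplectic \cite[Thms.\,1.4.2, 1.5.3]{Ar}.

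For both $H$ and $\GL_{2r}$, Satake parameters multiplied by $q^{1/2}$ transform by $\eta$. This identifies $\Psi({}^\eta\tau)$. Finally $m+\frac12$ is critical for each $\Sigma_i$ when $1\leq m\leq a_{\min}$, so (L2) applies.
\end{proof}

We fix $\tau$, $\varphi$ and $\Phi$. They do not depend on $m$ or $\chi$.

\section{Rank-one Eisenstein cohomology for $\SO(2n,1)$}

Let $\cC^*$ be $\cC(a_{\min},\epsilon)$ if $F\neq\Q$. If $F=\Q$, remove from it the pairs with $m=1$ and $\chi^2=1$. Fix $(m,\chi)\in\cC^*$, and put $k=m-1$ and $s_0=m-\frac12$. Let
\[
\cI_f(s)=\Ind_{P(\A_f)}^{\tilde G(\A_f)}(\chi_f|\cdot|^s\otimes\tau_f).
\]
At $s_0$ the unnormalised inducing character is $\chi_f|\cdot|^{m+p}$. So for $f\in\cI_f(s_0)$, the function ${}^\eta\!f(g)={}^\eta(f(g))$ lies in the corresponding space for ${}^\eta\chi$ and ${}^\eta\tau$.

For a holomorphic family $f_s$ through $f$, put
\[
\Omega(f_s)(y,g)=\Omega_{t,s}(y),\qquad t=f_s(g)(1).
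\]
This is a $P(F)$-equivariant form on $\tilde X\times\tilde G(\A_f)$. Let $E(f_s)$ be the meromorphic continuation of its sum over $P(F)\backslash\tilde G(F)$.

Fix Haar measures on the finite ad\`elic groups that give rational volumes to compact open subgroups. Pull-back to $\cS^G$, cup product and $\beta_k$ define a pairing
\[
\langle\ ,\ \rangle:H^{dn}(\cS^{\tilde G},\tilde M_k)\times H^{dp}_c(\cS^G,M)\to\C,
\]
since $\dim X=dn+dp$. This pairing commutes with $\eta$.

\begin{theorem}\label{eis}
The form $E(f_s)$ is holomorphic at $s_0$. Its value $E(f)$ there is closed, and
\[
\eta\bigl(\langle E(f),\Theta_\Phi\rangle\bigr)=\langle E({}^\eta\!f),\Theta_{{}^\eta\Phi}\rangle.
\]
\end{theorem}
\begin{proof}
\emph{Holomorphy.} The group $\tilde G$ has $F$-rank one. The constant term of $E(f_s)$ is $\Omega(f_s)$ plus its image under the global intertwining operator. The series has the same poles as its constant term. The poles of the operator in $\Re(s)>0$ are simple, and they produce square-integrable residues \cite[Ch.\,IV]{MW}. The Hecke system of $\cI_f(s_0)$ is
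\begin{equation}\label{sys}
\chi|\cdot|^{s_0}\boxplus\chi^{-1}|\cdot|^{-s_0}\boxplus\Sigma.
\end{equation}
By (A1) it can occur in the discrete spectrum only if $m=1$ and $\chi^2=1$.

Outside that case there is no pole. Eisenstein summation is then an intertwining map at $s_0$, so $E(f)$ is closed. By Lem.\,\ref{int}, the second part of its constant term is exact.

If $m=1$ and $\chi^2=1$, then $d\geq2$, and we argue as for Hilbert modular Eisenstein series of weight two; compare \cite{Ha}. By Lem.\,\ref{int}, each real factor $\Omega_s$ contributes a zero to the intertwined term. The finite part has at most a simple pole. So $E(f_s)$ is holomorphic at $s_0$, with constant term $\Omega(f)$. Moreover $\dd\Omega(f_s)$ is $s-s_0$ times a sum of terms, each retaining a factor $\Omega_s$. The Eisenstein series of these terms are holomorphic at $s_0$, so $\dd E(f)=0$.

In both cases $E(f)$ depends only on $f$ and is $\tilde G(\A_f)$-equivariant in $f$. Its class restricts on the boundary to the class of its constant term, which is $[\Omega(f)]$.

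\smallskip
\emph{The boundary class.} The boundary is homotopy equivalent to the quotient of $\tilde X\times\tilde G(\A_f)/K_f$ by $P(F)$. Each component is a classifying space for a group $\Gamma\subset P(F)$, which acts on $W\otimes_\Q\R$ by rational affine maps. On that component, $\Omega(f)$ is the pull-back of a closed polynomial form $\pm\sn(x)\kappa_k(t)$ on $W\otimes_\Q\R$. Its class is given by the group cocycle that integrates this form over the affine simplex with vertices $\gamma_0(0),\dots,\gamma_{dn}(0)$. The vertices are rational, so these integrals commute with $\eta$. Hence $\eta[\Omega(f)]=[\Omega({}^\eta\!f)]$.

\smallskip
\emph{The inner part.} It follows that $\delta=\eta[E(f)]-[E({}^\eta\!f)]$ lies in $H_!$. Its Hecke system is \eqref{sys} for the conjugate data. So $\delta=0$ unless $m=1$ and $\chi^2=1$.

In that case, represent $\delta$ by a harmonic form in the discrete spectrum with this Hecke system. Only its component of degree $n$ at every real place can pair nontrivially with $\Theta_{{}^\eta\Phi}$. We show that this component is zero.

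Suppose that a discrete representation $\tilde\pi$ contributes to it. The unitary cohomological representations of $\SO(2n,1)^\circ$ have cohomology in degrees $n\pm r$ for a single $r$, and $r=0$ only for the discrete series \cite{VZ}. So each real component $\tilde\pi_v$ is in the discrete series, with a lowest $\SO(2n)$-type $(\nu,\pm1)$. This weight has $n$ nonzero entries. Being tempered at infinity, $\tilde\pi$ is cuspidal. For a large finite set $S$, the partial $L$-function
\[
L^S(s,\chi\times\tilde\pi)=\zeta_F^S(s+\tfrac12)\,\zeta^S_F(s-\tfrac12)\,L^S(s,\chi\times{}^\eta\Sigma)
\]
has a pole at $\frac32=\frac12\dim\tilde V-(n-1)$.

By \cite[Thm.\,1.1]{GJS}, a pole at $\frac12\dim\tilde V-r>0$ implies that an extension of $\tilde\pi$ to $\rO(\tilde V)$, twisted by a quadratic character, has a nonzero theta lift to ${\rm Mp}_{2r}$. Hence all $\SO(2n)$-types of $\tilde\pi_v^\vee$ occur in functions on $\tilde V_v^{\,n-1}$. The stabiliser in $\SO(2n)$ of any point of this space contains a conjugate of $\SO(n+1)$. So each such type has an $\SO(n+1)$-fixed vector. By the branching law its highest weight has at most $n-1$ nonzero entries, a contradiction.
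\end{proof}

\section{The cup product and $L$-values}\label{cup}

\begin{theorem}\label{lor}
If $\Pi$ is Lorentzian of rank $n$, then $L_f(m,\chi\times\Pi)$ has exponent $n+1$ on $\cC^*$.
\end{theorem}
\begin{proof}
Let $(m,\chi)\in\cC^*$. Choose a finite set $S$ of finite places, containing those above $2$, outside which $V$, $W$, $\chi$, $\varphi$ and $\Phi$ are unramified. Let $K_S\subset G(F_S)$ be a compact open subgroup that fixes $\Phi$ and whose intersection with $H(F_S)$ fixes $\varphi$.

We have $P\cap G=H$, and $PG$ is open in $\tilde G$. So there is a unique $f_s\in\cI_f(s)$ with the following properties: it is spherical outside $S$; its restriction to $\tilde G(F_S)$ is supported on $P(F_S)K_S$; and it takes the value $\varphi$ on $K_S$. Put $f=f_{s_0}$. Then ${}^\eta\!f$ is the section attached in the same way to ${}^\eta\chi$ and ${}^\eta\varphi$.

We unfold as in \cite{MS,GPSR}. The set $P(F)\backslash\tilde G(F)$ is the set of isotropic lines in $\tilde V$. The lines outside $V$ form one $G(F)$-orbit, with stabiliser $H(F)$. For a line in $V$, the unipotent radical of its stabiliser in $G$ lies in that of its stabiliser in $\tilde G$. Such lines contribute zero by cuspidality. So for $\Re(s)\gg0$, Prop.\,\ref{archint} gives, up to a fixed sign,
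\[
\int_{\cS^G}\beta_k(E(f_s)\wedge\Theta_\Phi)=\prod_{v\mid\infty}Z_{k,v}(s)\int_{H(\A_f)\backslash G(\A_f)}B(f_s(g),g\Phi)\,\dd g.
\]
The integration over the places in $S$ multiplies $B(\varphi,\Phi)$ by the volume of the image of $K_S$, a positive rational number. By the unramified calculation of \cite{MS,GPSR}, with hyperspecial subgroups of volume one, the integration at $v\notin S$ multiplies it by
\[
\frac{L(s+\frac12,\chi_v\times\Pi_v)}{L(s+1,\chi_v\times\Sigma_v)\,L(2s+1,\chi_v^2)}.
\]
Continuing to $s_0$, we obtain
\[
\langle E(f),\Theta_\Phi\rangle=\mathsf p\cdot\mathsf r(m,\chi)\cdot A(m,\chi),\qquad
A(m,\chi)=\frac{L^S_f(m,\chi\times\Pi)}{L_f^S(m+\frac12,\chi\times\Sigma)\,L_f^S(2m,\chi^2)}.
\]
Here $\mathsf p$ is a nonzero multiple of $B(\varphi,\Phi)$, independent of $(m,\chi)$. The number $\mathsf r(m,\chi)\in\Q^\times$ is the above volume times $\prod_vJ(\mu^v,k)$. The numerator of $A$ is finite even at $m=1$, because a summand of $\Pi$ of degree one has archimedean components $\epsilon_v\neq\chi_v$.

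The same formula holds for the conjugate data. It has a constant $\mathsf p'$, again independent of $(m,\chi)$. It has the same $\mathsf r(m,\chi)$, since $\eta$ only permutes the $\mu^v$. By Thm.\,\ref{eis},
\[
\eta(A(m,\chi))\big/\,{}^\eta\!A(m,\chi)=\mathsf p'/\eta(\mathsf p).
\]
So $A$ has exponent $0$. The Euler factors at $S$ are finite and nonzero. They are compatible with $\eta$, by Prop.\,\ref{conj} for $\Pi$ and by \cite[Lemme 4.6]{Cl} for $\Sigma$, so we may restore them. The denominator then has exponent $p+2=n+1$, by Lem.\,\ref{aux} and (L1).
\end{proof}

\section{Proof of the main theorem}

We return to a cuspidal $\Pi$ of discrete or hyperbolic type. In hyperbolic type $\epsilon$ is given by Sect.\,\ref{crit}, and we put $e^+=n+1$. In discrete type we fix any family $\epsilon$ and put $e^+=n$.

\subsection{Adding auxiliary summands}

\begin{lemma}\label{add}
Suppose that $\Pi$ is not exceptional. There is a Lorentzian parameter $\Pi^+$, with the same $a_{\min}$ and with characters $\epsilon_v$, obtained from $\Pi$ by adding
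\begin{itemize}
\item at most one dihedral cuspidal representation $\Pi_0$ of $\GL_2$, with real parameters $I(2c_v)$, where $c_v\in\Z$ and $c_v>a_{\min}$; and
\item in discrete type, two quadratic characters $\omega_1,\omega_2$ with archimedean components $\epsilon_v$.
\end{itemize}
\end{lemma}
\begin{proof}
We include $\Pi_0$ only when (a), (b) and (c) hold. Then (d) fails, so $a^w_{2i-1}-a^w_{2i}\geq2$ for some real place $w$ and some $i\leq p/2$. Choose $c_w$ strictly between these two integers, and choose $c_v>a_1^v$ for $v\neq w$. Let $K/F$ be a CM extension ramified at some place where $\Pi$ is unramified. The compact group $(K\otimes\R)^\times/(F\otimes\R)^\times$ embeds in $\A_K^\times/K^\times\A^\times$. So the latter has a character of infinity type $(z/\bar z)^{c_v}$. Let $\Pi_0$ be its automorphic induction, which is of orthogonal type.

Next choose $\omega_1,\omega_2$, if needed, by weak approximation. We arrange that each added summand has ramified central character at some finite place where all the other summands are unramified.

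Choose alternating $\lambda_v$ at the real places, as in (A3), and start with $\lambda_v=1$ at the finite places. We first arrange \eqref{amf} for the summand $\Pi$.
\begin{itemize}
\item If $p$ is odd, reversing the alternation at one place reverses the product, so one of the two choices works.
\item If $p$ is even and $\Pi_0$ is absent, the product is $(-1)^{dp/2}$. This is $1$ when (a) or (b) fails. Otherwise (c) fails, so $z_v(\Pi)\neq0$ at some finite $v$, and we change $\lambda_v$ there.
\item If $\Pi_0$ is present, the insertion of $c_w$ makes the factor at $w$ equal to $+1$. The other $d-1$ real factors are $-1$, and $d-1$ is even.
\end{itemize}
At the finite place chosen for it, each added summand has a ramified orthogonal constituent of odd multiplicity that occurs in no other summand. Changing $\lambda_v$ on that basis vector, if necessary, gives \eqref{amf} for this summand and affects no other. Now apply (A2) and (A3).
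\end{proof}

\subsection{To the right of the centre}

\begin{proposition}\label{right}
In hyperbolic type, ${}^\eta\Pi$ has the same characters $\epsilon_v$ as $\Pi$. In either type, define $c_\eta$ by \eqref{defc} with $A=L_f(m,\chi\times\Pi)$ and $e=e^+$. Then $c_\eta^2$ is constant on $\cC(a_{\min},\epsilon)$. If $\Pi$ is not exceptional, $c_\eta$ itself is constant.
\end{proposition}
\begin{proof}
Suppose first that $\Pi$ is not exceptional. The claim about $\epsilon_v$ is Lem.\,\ref{cuspclass} for $\Pi^+$. Each added summand has exponent $1$, by (L1) or by (L2) for $\Pi_0|\cdot|^{-1/2}$. Adding $\Pi_0$ raises the rank by one, and so does adding $\omega_1\boxplus\omega_2$. Dividing out their $L$-values in Thm.\,\ref{lor} gives exponent $e^+$ on $\cC^*$. This settles the case $F\neq\Q$.

For the remaining cases we use base change \cite{AC}. Let $F'/F$ be totally real and cyclic of prime degree $l$, with character $\vartheta$. Suppose it is ramified at a place where $\Pi$ is unramified. Then $\Pi\not\cong\Pi\otimes\vartheta$, so $\Pi_{F'}$ is cuspidal. It is self-dual and has the same real parameters as $\Pi$. These are not symplectic, so $\Pi_{F'}$ is of orthogonal type. We have ${}^\eta(\Pi_{F'})=({}^\eta\Pi)_{F'}$ by comparing Hecke systems. Let $c'_\eta$ be the function attached to $\Pi_{F'}$. The factorisation of its $L$-function and the transformation law of Gauss sums give
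\begin{equation}\label{bc}
c'_\eta(m,\chi\circ N_{F'/F})=\text{const}\cdot\prod_{i=0}^{l-1}c_\eta(m,\chi\vartheta^i).
\end{equation}

Suppose that $F=\Q$ and $\Pi$ is not exceptional. Take $l=3$; if (c) fails, take $F'$ split at a place where it fails. Then $\Pi_{F'}$ is not exceptional, so \eqref{bc} is constant. Let $(1,\chi)\in\cC(a_{\min},\epsilon)$ with $\chi^2=1$, and let $\psi$ have order $5$. Compare \eqref{bc} at $(1,\chi)$ and at $(1,\chi\psi)$. Five of the six pairs that appear lie in $\cC^*$. So $c_\eta(1,\chi)$ equals the constant value of $c_\eta$ on $\cC^*$.

Finally suppose that $\Pi$ is exceptional, and take $l=2$. Then $[F':\Q]$ is even, so $\Pi_{F'}$ is not exceptional. This gives the claim about $\epsilon_v$, and shows that $c_\eta(m,\chi)c_\eta(m,\chi\vartheta)$ is constant. Apply this to three such characters $\vartheta_1$, $\vartheta_2$ and $\vartheta_1\vartheta_2$. It follows that
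\[
c_\eta(m,\chi)^2=\frac{c_\eta(m,\chi)c_\eta(m,\chi\vartheta_1)\cdot c_\eta(m,\chi)c_\eta(m,\chi\vartheta_2)}{c_\eta(m,\chi\vartheta_1)c_\eta(m,\chi\vartheta_2)}
\]
is constant.
\end{proof}

\subsection{To the left of the centre}
For every critical pair put
\[
c_\eta(m,\chi)=\eta(\cL(m,\chi\times\Pi))/\cL(m,{}^\eta\chi\times{}^\eta\Pi).
\]
This agrees with the earlier definition when $m\geq1$. For $m\leq0$ we use the functional equation
\[
L_f(m,\chi\times\Pi)=\varepsilon_f(m,\chi\times\Pi)\,\gamma_\infty(m,\chi\times\Pi)\,L_f(1-m,\chi^{-1}\times\Pi).
\]
Each $I(2a_j^v)$ contributes a rational multiple of $(2\pi i)^{2m-1}$ to $\gamma_\infty$. In hyperbolic type, $\epsilon_v\oplus\epsilon_v$ contributes a rational multiple of $(2\pi i)^{2m-2}$. So $\gamma_\infty$ is $(2\pi i)^{d(2nm-e^+)}$ times a nonzero rational number, which is the same for all conjugates.

By Prop.\,\ref{conj} and the Galois behaviour of local constants \cite[Sect.\,5]{De},
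\[
\eta(\varepsilon_f(m,\chi\times\Pi))=({}^\eta\chi^{2n}\omega)(u_\eta)\,\varepsilon_f(m,{}^\eta\chi\times{}^\eta\Pi).
\]
The square root of the discriminant of $F$ enters to an even power and plays no role. The exponent in $\cL$ for $m\leq0$ is $2n-e^+$. Combining these formulas gives
\begin{equation}\label{fe}
c_\eta(m,\chi)=\omega(u_\eta)\,c_\eta(1-m,\chi^{-1}).
\end{equation}

\subsection{End of the proof}
Part (i) of Thm.\,\ref{main} follows from Prop.\,\ref{conj}, Sect.\,\ref{crit} and Prop.\,\ref{right}. Since $\eta(\g(\omega))=\omega(u_\eta)\g(\omega)$, the formula in (ii) is equivalent to
\begin{equation}\label{goal}
c_\eta(m,\chi)=\pm\,\omega(u_\eta)^j\,c_\eta(m',\chi').
\end{equation}

In hyperbolic type, $j=0$ exactly when $m$ and $m'$ lie on the same side of $\frac12$. So \eqref{goal} follows from Prop.\,\ref{right} and \eqref{fe}, with the sign $+$ if $\Pi$ is not exceptional.

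In discrete type, $\Pi|\cdot|^{1/2}$ is regular algebraic. By \cite[Thm.\,7.21]{HR}, the ratio of the completed values at two critical integers $m,m+1$ is, equivariantly, a relative period that depends only on $\Pi$ and on $\chi_\infty\sgn^m$. The ratio of the archimedean factors is $(2\pi)^{dn}$ times a rational number that is the same for all conjugates. So $c_\eta(m,\chi)/c_\eta(m+1,\chi)$ depends only on $\chi_\infty\sgn^m$. Evaluate it by \eqref{fe}, at $m=0$ and a quadratic character with these signs. We get
\[
c_\eta(m,\chi)=\omega(u_\eta)\,c_\eta(m+1,\chi),
\]
which is the relation of \cite{BR,CCDR}. It gives \eqref{goal} with the sign $+$ when $\chi=\chi'$. It also reduces the general case to $m=m'=1$, where Prop.\,\ref{right} applies.

Thus every $\eta$ fixing the number field $\Q(\Pi,\chi,\chi')$ fixes $R(\Pi,\chi,\chi')^2$. Under the hypotheses of (iii) it fixes $R(\Pi,\chi,\chi')$. This proves Thm.\,\ref{main}.\hfill$\Box$

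\subsection{A comment on the exceptional sign}\label{final}
Deligne's conjecture predicts the sign $+$ in all cases. For exceptional $\Pi$ we have proved only the reciprocity law for the square, apart from the case noted in (iii). The obstacle is the multiplicity formula. The integers $a_{2i-1}^v$ and $a_{2i}^v$ are consecutive, so no added summand can separate them. Alternating characters therefore give the value $(-1)^{dp/2}=-1$ to the product \eqref{amf} for $\Pi$, and by (c) no finite place can change it. Hence an exceptional $\Pi$ is a summand of no Lorentzian parameter over $F$, and Lem.\,\ref{add} cannot be extended to it.

\end{document}
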